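# Surface-order fluctuations are Gaussian, with an application to Coulomb gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lahiri and Robinson found that sums of negatively dependent linear random fields can be dominated by the edge of the sampling region, and proved a central limit theorem in that regime. We show that for smooth, positively curved convex regions this theorem is universal. In dimension $d\ge2$, every stationary random measure with surface-order variance and trivial tail, or completely positive entropy, is asymptotically normal. No mixing rate and no moment beyond the second is needed. For the Coulomb gas with periodic boundary conditions, at every temperature, we prove that the number of particles in a large disc is asymptotically normal in almost every ergodic component of each two-dimensional limit state. In three dimensions we prove the area law $\operatorname{Var}X(B_R)=O(R^2)$ and a conditional central limit theorem.

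## 1. Introduction

### 1.1 Earlier results

Lahiri and Robinson [LR] studied sums of linear fields on $\mathbb Z^d$ over dilates $RD$ of a region $D$. Under strong negative dependence they found an *edge effect*: the variance has order $R^{d-1}$. In statistical mechanics this is called the area law, or class I hyperuniformity. After averaging over $R$, it is the slowest possible growth for balls [Be].

**Linear fields.** The edge theorem [LR, Theorem 4.3] assumes a regularly varying envelope for the coefficients, and assumes that the limiting edge variance exists. Surgailis [Su] studied edge effects on rectangles. Central limit theorems (CLTs) for arbitrary square-summable coefficients are known for intervals [IL] and rectangles [MW], provided the variance diverges.

**Nonlinear fields and point processes.** Martin and Yalcin [MY] and Lebowitz [Lb] derived the area law and Gaussian charge fluctuations for Coulomb systems, *assuming* decay of truncated correlations. Later CLTs use correlations of all orders [NS, KY] or special structure [So, FL]. Under purely qualitative hypotheses, Peligrad and Wu [PW] and Björklund [Bj] proved CLTs for Fourier transforms at almost every frequency. As [Bj] stresses, these say nothing about frequency zero, that is, about number fluctuations.

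**Coulomb gases.** In the plane, smooth linear statistics are asymptotically normal at every temperature [LS, BBNY, Se]. For particle counts, Leblé [Le1] proved that the variance is $o(R^2)$. Using [Se], Lachièze-Rey [La] recently obtained $O(R)$ for $d=2$ and $O(R^2\log R)$ for $d=3$, for stationary limits of confined gases. To our knowledge, a CLT for counts was known only at the determinantal temperature. We have not seen the text of the recent preprint [BL] on a planar fluid phase, which may overlap with Theorem 2 in that phase.

### 1.2 Results

Throughout, $d\ge2$, $B_r$ is the centred ball of radius $r$, and $\hat\varphi(\xi)=\int\varphi(x)e^{-i\xi\cdot x}dx$. A *curved body* is a compact convex set $D$ with $0$ in its interior and a $C^\infty$ boundary of positive Gaussian curvature. Let $p(\xi)$ be the boundary point with outer normal $\xi/|\xi|$, and let $K(\xi)$ be the curvature there. Put
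$$m_D(\xi)=(2\pi)^{d-1}|\xi|^{-d-1}\big(K(\xi)^{-1}+K(-\xi)^{-1}\big),\qquad m_D(0)=\infty .$$

Let $\mathbb R^d$ act measurably on a standard probability space, preserving the measure, with induced operators $U_x$. Let $X$ be a signed random measure with $U_xX(\varphi)=X(\varphi(\cdot-x))$ and $E[|X|(B_1)^2]<\infty$. We work in either of two settings.

- **(T)** The probability space is generated by a stationary ergodic random field or marked point process $\eta$. We write $\mathcal F_B$ for the σ-field generated by $\eta$ in $B$, and $\mathcal T=\bigcap_r\mathcal F_{B_r^c}$ for the tail. The measure $X$ need not depend locally on $\eta$.
- **(E)** The action of $\mathbb Z^d$ has completely positive entropy: it has no nontrivial factor of zero entropy. Here $\mathcal T$ denotes the trivial σ-field.

Put $X^\circ(\varphi)=X(\varphi)-E[X(\varphi)\mid\mathcal T]$. The spectral measures $\mu^\circ\le\mu$ are defined by
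$$\operatorname{Var}X(\varphi)=\int|\hat\varphi|^2d\mu,\qquad E|X^\circ(\varphi)|^2=\int|\hat\varphi|^2d\mu^\circ .$$
These formulas hold on the span of Schwartz functions and indicators of convex bodies; see [Bj, §2.2] for the standard construction.

**Theorem 1.** *Assume (T) or (E), and suppose that $\operatorname{Var}X(B_R)=O(R^{d-1})$ as $R\to\infty$. Then for every curved body $D$,*
$$R^{-(d-1)/2}X^\circ(RD)\Rightarrow N(0,\sigma_D^2),\qquad \sigma_D^2=\int m_D\,d\mu^\circ<\infty .$$
*The second moments converge, and the conditional characteristic functions given $\mathcal T$ converge in $L^1$ to $e^{-t^2\sigma_D^2/2}$. Moreover $\sigma_D>0$ unless $X$ is $\mathcal T$-measurable.*

If $\mathcal T$ is trivial, this is the ordinary CLT for $X(RD)-EX(RD)$. It therefore covers every factor of a marked Poisson process, and every stationary tail-trivial Gibbs state, that obeys the area law. Section 6 shows that the theorem fails if the variance bound is relaxed by any diverging factor, and that it fails for cubes.

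Next we define the Coulomb gas. Let $\mathbb T=\mathbb R^d/L\mathbb Z^d$, where $L\ge100$ and $N=L^d$ is an integer. Let $g$ solve $-\Delta g=\delta_0-1/N$ on $\mathbb T$, with mean zero. Let $P_L$ be the probability measure on $\mathbb T^N$ with density proportional to
$$e^{-\beta H},\qquad H=\sum_{i<j}g(x_i-x_j).$$
For $d=2$ the determinantal value is $\beta=4\pi$. We identify $X=\sum_i\delta_{x_i}$ with its periodic lift to $\mathbb R^d$. A *limit state* is a subsequential weak limit of its law as $L\to\infty$. We use setting (T) with $\eta=X$.

**Theorem 2.** *Let $d\in\{2,3\}$, let $\beta>0$, and let $D$ be a curved body.*

*(a) $\operatorname{Var}_{P_L}X(RD)\le C(\beta,D)R^{d-1}$ for all $L$ and all $R>0$. Limit states exist, are stationary with intensity one, and satisfy the same bound.*

*(b) In almost every ergodic component of every limit state, there is $\sigma_D\in(0,\infty)$ such that*
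$$R^{-(d-1)/2}\big(X(RD)-E[X(RD)\mid\mathcal T]\big)\Rightarrow N(0,\sigma_D^2).$$

*(c) If $d=2$, then $E[X(RD)\mid\mathcal T]=|RD|$ in almost every component. Hence $\operatorname{Var}X(RD)\sim\sigma_D^2R$ and*
$$\frac{X(RD)-|RD|}{\sqrt R}\Rightarrow N(0,\sigma_D^2).$$

We treat only periodic boundary conditions, and we do not prove that limit states are unique or ergodic. In a non-ergodic state the limit law is the corresponding mixture of Gaussians. For $d=3$ the conditional centring allows for a crystalline phase; it equals $|RD|$ whenever the tail is trivial.

Finally we return to the setting of [LR]. Write $S_R=\sum_{n\in RD\cap\mathbb Z^d}Z(n)$.

**Theorem 3.** *Let $D$ be a curved body.*

*(a) Let $\mathbb Z^d$ act as in (E), or as in (T) with trivial tail. Let $Z(n)=U_nZ(0)$ be centred, with $EZ(0)Z(n)=\int_{[-\pi,\pi]^d}e^{in\cdot\xi}f(\xi)d\xi$. Extend $f$ periodically. If $f$ is bounded and $\int_{B_1}f|\xi|^{-d-1}d\xi<\infty$, then*
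$$R^{1-d}\operatorname{Var}S_R\to\sigma^2:=\int_{\mathbb R^d}m_Df,\qquad R^{-(d-1)/2}S_R\Rightarrow N(0,\sigma^2).$$

*(b) Let $Z(n)=\sum_j\alpha(n-j)\varepsilon(j)$, where the $\varepsilon(j)$ are independent, with mean $0$, variance $1$ and uniformly integrable squares. For every nonzero $\alpha\in\ell^2(\mathbb Z^d)$,*
$$\liminf_{R\to\infty} R^{1-d}\operatorname{Var}S_R>0,\qquad S_R/\sqrt{\operatorname{Var}S_R}\Rightarrow N(0,1).$$

For curved bodies, (a) removes linearity and computes the edge variance whose existence [LR] assume. Part (b) covers all their dependence regimes with no condition on the coefficients.

The idea behind Theorem 1 is that curvature spreads the Fourier mass of the boundary over all directions. Normalized boundary sums are then uniformly bounded operators on $L^2$, so the CLT survives $L^2$ approximation of the summand.

## 2. Curved bodies

Put $q_R=R^{-(d-1)/2}\widehat{1_{RD}}$. The classical stationary phase formula of Hlawka and Herz [Hl, He] states that
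$$|q_R(\xi)|\le C|\xi|^{-(d+1)/2}\qquad(R>0),\tag{1}$$
and that, locally uniformly in $\xi\ne0$ as $R\to\infty$,
$$q_R(\xi)=\frac{(2\pi)^{(d-1)/2}}{|\xi|^{(d+1)/2}}\sum_\pm\frac{e^{\pm i(d+1)\pi/4}}{K(\pm\xi)^{1/2}}\,e^{-iR\xi\cdot p(\pm\xi)}+O(R^{-1}).\tag{2}$$

By (2), the average of $|q_R(\xi)|^2$ over $R\in[t,2t]$ tends to $m_D(\xi)$. This also holds at $\xi=0$. Fatou's lemma gives
$$\int m_D\,d\mu\le\liminf_{t\to\infty}\frac1t\int_t^{2t}R^{1-d}\operatorname{Var}X(RD)\,dR.\tag{3}$$
By (1) and (3), the area law is equivalent to the known spectral condition
$$\int|\xi|^{-d-1}d\mu(\xi)<\infty.\tag{4}$$

**Lemma 4.** *Let $\theta\in\mathbb R^d$, and let $u\in L^1$ have compact support avoiding $0$ and $-\theta$. Then*
$$\int u(\xi)\,q_R(\xi)\overline{q_R(\xi+\theta)}\,d\xi\to1_{\{\theta=0\}}\int u\,m_D .$$

*Proof.* Insert (2). This gives four oscillatory integrals, indexed by signs $s,s'$. Since $\nabla[\xi\cdot p(s\xi)]=p(s\xi)$, their phases have gradients $p(s\xi)-p(s'(\xi+\theta))$.

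If $\theta=0$, the two terms with $s=s'$ add up to $\int um_D$. In every other case the gradient is nonzero outside a line, because $p$ is injective on directions. A line is a null set, since $d\ge2$. The phase therefore pushes absolutely continuous measures forward to absolutely continuous measures, and the Riemann–Lebesgue lemma applies. ∎

Let $\Gamma=h\mathbb Z^d$ and $\Gamma^*=(2\pi/h)\mathbb Z^d$. For $a\in\ell^1(\Gamma)$ write $\hat a(\xi)=\sum_x a(x)e^{-i\xi\cdot x}$. Call real weights $a_R\in\ell^1(\Gamma)$ *admissible* if

- **(A1)** $\sup_R\|\hat a_R\|_\infty<\infty$ and $\|a_R\|_\infty\to0$;
- **(A2)** $\sum_xa_R(x)a_R(x+z)e^{-i\theta\cdot x}\to0$ for all $z\in\Gamma$ and $\theta\notin\Gamma^*$.

**Lemma 5.** *Let $\chi\in C_c^\infty(\mathbb R^d\setminus\{0\})$ be real and even. Define the Schwartz function $w_R$ by $\hat w_R=\chi q_R$. For every $h>0$, the weights $a_R=h^dw_R|_\Gamma$ are admissible.*

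*Proof.* By Poisson summation,
$$\hat a_R(\xi)=\sum_{m\in\Gamma^*}(\chi q_R)(\xi+m),\tag{5}$$
which is uniformly bounded by (1). Also $\|w_R\|_\infty\le R^{-(d-1)/2}\|\check\chi\|_1$, where $\check\chi$ is the inverse transform. This proves (A1).

Again by Poisson summation, the sum in (A2) equals
$$\Big(\frac h{2\pi}\Big)^d\sum_{m\in\Gamma^*}\int e^{i\xi\cdot z}\,\hat w_R(\xi)\,\overline{\hat w_R(\xi-\theta-m)}\,d\xi .$$
Only a fixed finite set of $m$ contributes, and each term tends to zero by Lemma 4. ∎

## 3. A CLT for admissible weights

**Proposition 6.** *Let $\Gamma$ act ergodically in setting (T), or with completely positive entropy and $\mathcal T$ trivial. Let $a_R$ be admissible, and put $W_R(Y)=\sum_xa_R(x)U_xY$. If $Y\in L^2$ is real and $E[Y\mid\mathcal T]=0$, then the spectral measure of $Y$ is absolutely continuous, and*
$$E[e^{itW_R(Y)}\mid\mathcal T]-e^{-t^2v_R/2}\to0\ \text{ in }L^1,\qquad v_R=EW_R(Y)^2 .$$

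*Proof.* By (A1), Parseval's identity and the spectral theorem,
$$\|a_R\|_2\le C,\qquad\|W_R(G)\|_2\le C\|G\|_2\quad(G\in L^2).\tag{6}$$
Moreover, for $G\in L^1$ and $z\in\Gamma$,
$$\sum_xa_R(x)a_R(x+z)(U_xG-EG)\to0\quad\text{in }L^1.\tag{7}$$
Indeed, for $G\in L^2$ the spectral measure of $G-EG$ has no atom at the trivial character, by ergodicity. So (A2) and dominated convergence give convergence in $L^2$. The case $G\in L^1$ follows by approximation, since $\|a_R\|_2\le C$.

*Setting (T).* We use Bolthausen's form of Stein's method [Bo] with conditionally centred variables (compare [CJ]). The point is to use two approximations of $Y$ at once, one local and one conditionally centred.

Fix $\epsilon\in(0,1)$. Choose a bounded $\mathcal F_{B_r}$-measurable $G$ with $\|Y-G\|_2<\epsilon$. Then $\|E[G\mid\mathcal T]\|_2<\epsilon$. By backward martingale convergence we may enlarge $r$ so that $\|E[G\mid\mathcal F_{B_r^c}]\|_2<\epsilon$. Put
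$$F=G-E[G\mid\mathcal F_{B_r^c}],\qquad W=W_R(G),\qquad W'=W_R(F),$$
$$W_x=\sum_{z\in\Gamma,\,|z|\le2r}a_R(x+z)U_{x+z}G .$$
By (6), both $W$ and $W'$ are within $C\epsilon$ of $W_R(Y)$ in $L^2$, uniformly in $R$.

The variable $W-W_x$ is measurable with respect to $\mathcal F_{(x+B_r)^c}\supset\mathcal T$. Given that σ-field, $U_xF$ has mean zero. Hence
$$\begin{aligned}E[W'e^{itW}\mid\mathcal T]&=\sum_xa_R(x)\,E\big[U_xF\;e^{itW}(1-e^{-itW_x})\mid\mathcal T\big]\\&=it\,E[Qe^{itW}\mid\mathcal T]+O_{G,r}\big(t^2\|a_R\|_\infty\|a_R\|_2^2\big),\end{aligned}$$
where $Q=\sum_xa_R(x)(U_xF)W_x$. For the same reason $EQ=E[W'W]$, and so $|EQ-v_R|\le C\epsilon$. Applying (7) to the finitely many variables $F\,U_zG$ shows that $Q-EQ\to0$ in $L^1$.

Thus the $L^1$-valued function $\phi(t)=E[e^{itW}\mid\mathcal T]$ satisfies
$$\|\phi'(t)+tv_R\phi(t)\|_1\le C\epsilon(1+|t|)+o(1)$$
uniformly on bounded intervals, with $C$ independent of $\epsilon$. Now use
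$$\phi(t)-e^{-t^2v_R/2}=\int_0^te^{-(t^2-s^2)v_R/2}\big(\phi'(s)+sv_R\phi(s)\big)ds,$$
and let $R\to\infty$ and then $\epsilon\to0$. This proves the limit theorem.

Also $E[G\,U_xF]=0$ for $|x|>2r$, so the cross-spectral measure of $F$ and $G$ has a trigonometric polynomial as its density. It is within $C\epsilon$ of the spectral measure of $Y$ in total variation. The latter is therefore absolutely continuous.

*Completely positive entropy.* We use the following consequence of Kamiński's theorem on perfect σ-fields ([Ka]; see [Bj, §1.3]). There are σ-fields $\mathcal A_x$, translates of $\mathcal A_0$ and increasing in the lexicographic order, such that
$$L^2\ominus\{\text{constants}\}=\bigoplus_{x\in\Gamma}U_x\mathcal K,\qquad\mathcal K=L^2(\mathcal A_0)\ominus L^2(\mathcal A_{-he_d}).$$
By (6), both assertions are preserved under $L^2$ limits. So we may take a finite sum $Y=\sum_jU_jM_j$ with real $M_j\in\mathcal K$. Its spectral density is a trigonometric polynomial, and
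$$W_R(Y)=\sum_xd_x,\qquad d_x=\sum_ja_R(x-j)U_xM_j .$$
The $d_x$ are martingale differences in lexicographic order. They satisfy Lindeberg's condition, by (A1) and the bound
$$d_x^2\le\Big(\sum_ja_R(x-j)^2\Big)\,U_x\sum_jM_j^2 .$$
By (7), $\sum_xd_x^2-v_R\to0$ in $L^1$. Truncate the sum to finitely many $x$, with $L^2$ error $o(1)$. McLeish's martingale CLT [Mc] then applies along every subsequence on which $v_R$ converges. ∎

## 4. Proofs of Theorems 1 and 3

**Proof of Theorem 1.** Condition (4) holds. Take $\chi$ and $w_R$ as in Lemma 5, with $0\le\chi\le1$. By (1),
$$\sup_R\big\|R^{-(d-1)/2}X^\circ(RD)-X^\circ(w_R)\big\|_2^2\le C\int(1-\chi)^2|\xi|^{-d-1}d\mu.\tag{8}$$

Choose a real function $\gamma$ with $\hat\gamma\in C_c^\infty$ and $\hat\gamma=1$ on $\operatorname{supp}\chi$. For small $h$, (5) gives $\hat a_R\hat\gamma=\hat w_R$. Therefore
$$X^\circ(w_R)=W_R(Y),\qquad Y=X^\circ(\gamma).$$

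We choose $h$ so that Proposition 6 applies. In setting (T), the action of $\Gamma$ is ergodic unless $\Gamma^*$ contains a nonzero eigenfrequency of the $\mathbb R^d$-action. There are only countably many eigenfrequencies, so only countably many $h$ are excluded. In setting (E), take $h=1/n$. A zero-entropy factor for $\Gamma$ has zero entropy for the finite-index subgroup $\mathbb Z^d$, so it is trivial.

The spectral measure of $Y$ under $\Gamma$ is the periodization of $|\hat\gamma|^2\mu^\circ$. Since $\chi$ is arbitrary and $\mu(\{0\})=0$, Proposition 6 shows that $\mu^\circ$ is absolutely continuous. Lemma 4 then gives
$$v_R=\int\chi^2|q_R|^2d\mu^\circ\to\int\chi^2m_D\,d\mu^\circ .$$
Apply Proposition 6, and let $\chi\to1$ pointwise off the origin. The right side of (8) tends to zero by (4). This proves the convergence statements.

Finally, $m_D>0$. So $\sigma_D=0$ forces $\mu^\circ=0$, which means that $X$ is $\mathcal T$-measurable. ∎

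**Proof of Theorem 3(a).** Let $\phi$ be a Schwartz function such that $\hat\phi$ is even, takes values in $[0,1]$, equals $1$ on $B_{1/2}$ and vanishes outside $B_1$. Put $\phi_\epsilon=\epsilon^{-d}\phi(\cdot/\epsilon)$. For $\epsilon<1/2$ let $\chi(\xi)=\hat\phi(\epsilon\xi)-\hat\phi(\xi/\epsilon)$. Then
$$1_{RD}=e_R+R^{(d-1)/2}w_R+1_{RD}*\phi_{1/\epsilon},\qquad e_R=1_{RD}-1_{RD}*\phi_\epsilon .$$
We sum each term against $Z$. By Poisson summation and (1), the last term contributes variance at most $CR^{d-1}\int_{B_\epsilon}f|\xi|^{-d-1}$.

For the first term,
$$|e_R(x)|\le C\big(1+\operatorname{dist}(x,\partial(RD))/\epsilon\big)^{-d}.$$
Hlawka's lattice point theorem [Hl] gives $\#(\mathbb Z^d\cap RD)=|RD|+o(R^{d-1})$. Hence, for $R\ge R(\epsilon)$ and all $t\ge\epsilon$, at most $Ct(R+t)^{d-1}$ lattice points lie within distance $t$ of $\partial(RD)$. (For $t\le1$ compare the bodies $(R\pm Ct)D$; for $t\ge1$ compare volumes.) Summing over $t=2^j\epsilon$ gives $\sum_ne_R(n)^2\le C\epsilon R^{d-1}$. So the first term contributes variance at most $C\|f\|_\infty\epsilon R^{d-1}$.

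Proposition 6, with $h=1$, applies to the middle term. By (5) and Lemma 4, its normalized variance is
$$\sum_{m\in2\pi\mathbb Z^d}\int_{\mathbb R^d}f(\xi)\,(\chi q_R)(\xi)\,\overline{(\chi q_R)(\xi+m)}\,d\xi\to\int\chi^2m_Df .$$
Let $\epsilon\to0$. ∎

**Proof of Theorem 3(b).** Let $\Lambda=RD\cap\mathbb Z^d$. Then $S_R=\sum_j\theta_R(j)\varepsilon(j)$, where $\hat\theta_R=\overline{\hat\alpha}\,\widehat{1_\Lambda}$. Also
$$\operatorname{Var}S_R=\|\theta_R\|_2^2=\int_{[-\pi,\pi]^d}|\widehat{1_\Lambda}|^2f,\qquad f=(2\pi)^{-d}|\hat\alpha|^2 .$$
Choose a bounded even $f_1$ with $0\le f_1\le f$ that vanishes near $0$ and has positive integral. The variance computation in (a) used only the hypotheses on the spectral density. Applied to $f_1$, it gives $\|\theta_R\|_2^2\ge cR^{d-1}$ for large $R$.

For $\delta>0$, write on $[-\pi,\pi]^d$
$$\overline{\hat\alpha}=\overline{\hat\alpha}\,1_{B_\delta}+\sum_{l=1}^d(1-e^{-i\xi_l})\hat b_l,\qquad b_l\in\ell^2 .$$
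This is possible because $\sum_l|1-e^{-i\xi_l}|^2$ is bounded below outside $B_\delta$. By Cauchy–Schwarz, the first part contributes at most $C\delta^{d/2}\|\theta_R\|_2$ to $\|\theta_R\|_\infty$.

The other parts contribute $b_l*u_l$, where $u_l=1_\Lambda-1_{\Lambda+e_l}$. Here $\|u_l\|_\infty\le1$ and $\|u_l\|_2\le CR^{(d-1)/2}$. Splitting $b_l$ into a finitely supported sequence and one of small $\ell^2$ norm gives $\|b_l*u_l\|_\infty=o(R^{(d-1)/2})$.

Since $\delta$ is arbitrary, $\|\theta_R\|_\infty/\|\theta_R\|_2\to0$. Together with $\|\theta_R\|_2\to\infty$, this is the hypothesis of the Lindeberg-type CLT [LR, Theorem 6.1]. ∎

## 5. The Coulomb gas

In this section $d\in\{2,3\}$, and constants may depend on $\beta$ but not on $L$. Until §5.4, expectations are taken under $P_L$, which is translation invariant.

Fix a smooth radial probability density $\rho$ supported in $B_1$, and put $\rho_2=\rho*\rho$. Note that $\hat\rho(k)\ge\cos1>1/2$ for $|k|\le1$. Define
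$$\Phi=\sum_ig(\cdot-x_i),\qquad V=\Phi*\rho,\qquad\text{so that}\quad\Delta V=1-X*\rho .$$
Let $g_0$ be the fundamental solution of $-\Delta$ on $\mathbb R^d$, and let $\kappa=g_0-g_0*\rho_2$. By Newton's theorem, $\kappa\ge0$ and $\kappa$ vanishes outside $B_2$. Also $|\nabla^j\kappa(z)|\le C|z|^{2-d-j}$ for $j=1,2$, and $\kappa(z)\ge c|z|^{2-d}$ near $0$. Comparing Laplacians and means gives, on $\mathbb T$,
$$g=g*\rho_2+\kappa-N^{-1}\textstyle\int\kappa.\tag{9}$$
By scaling from the unit torus, $|\nabla g(z)|\le C\operatorname{dist}(z,L\mathbb Z^d)^{1-d}$. Hence $|\nabla(g*\rho)|\le C$.

### 5.1 Local bounds

The next lemma takes the place of the local laws of [AS]. It combines a one-particle move, as in [Am, CH], with a maximum principle in the spirit of [Th].

**Lemma 7.** *There is a random variable $M\ge1$ with $Ee^M\le C$ such that*
$$X(B_{10})\le CM,\qquad\sum_{x\ne x'\in X\cap B_{10}}|x-x'|^{2-d}\le CM^2,\qquad|\nabla V(0)|\le CM .$$

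*Proof.* For a point $x$ of the lifted configuration, let $\Phi_x=\Phi-g(\cdot-x)$ be the potential of the other particles. Put $J(x,y)=\Phi_x(x)-\Phi_x(y)$.

Given the other particles, $x_i$ has density proportional to $e^{-\beta\Phi_{x_i}(\cdot)}$. Its unconditional law is uniform. Exchanging the two integration variables therefore gives, for $u\ge0$ on $\mathbb T^2$,
$$E\int_{\mathbb T}u(x_i,y)e^{\beta J(x_i,y)}dy=E\int_{\mathbb T}u(y,x_i)\,dy=N^{-1}\iint u .$$
Sum over $i$, taking for $u$ the periodization of $e^{-|x|-|y|}$. This shows that
$$Q=\sum_{x\in X}\int_{\mathbb R^d}e^{-|x|-|y|}e^{\beta J(x,y)}dy$$
has $EQ\le C$. Put $M=1+\log(1+Q)$.

Let $x\in X$, and let $\nu\le C$ be a probability density supported in $\{|y|\le|x|+2\}$. Jensen's inequality gives $\exp(\beta\int J_+\nu)\le1+Ce^{2|x|}Q$. Thus
$$\int J_+(x,y)\nu(y)\,dy\le C(M+|x|).\tag{10}$$
With $\nu=\rho_2(\cdot-x)$, (9) and (10) give
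$$\sum_{x'\in X\setminus\{x\}}\kappa(x-x')\le C(M+|x|).$$
Covering $B_{10}$ by small balls and using the lower bound on $\kappa$ yields the first two claims.

Since $\Delta\Phi_x\le1$, the mean value inequality gives $\int_{x+B_2}J(x,y)dy\ge-C$. Combined with (10), this gives
$$\int_{x+B_2}|J(x,y)|\,dy\le C(M+|x|).\tag{11}$$

Let $z_*$ maximize $V(z)-|z|^2/(4d)$ over $\mathbb R^d$. Then $\Delta V(z_*)\le1/2$, so $(X*\rho)(z_*)\ge 1/2$. Hence some $x\in X$ satisfies $|x-z_*|\le1$. For $|y|\le1$, (11) and (10) give respectively
$$(\Phi_x*\rho)(z_*)-\Phi_x(x)\le C(M+|x|),\qquad\Phi_x(x)-(\Phi_x*\rho)(y)\le C(M+|x|).$$
Now $V=\Phi_x*\rho+(g*\rho)(\cdot-x)$, and $g*\rho$ is uniformly Lipschitz. So $V(z_*)-V(y)\le C(M+|z_*|)$. By the choice of $z_*$, for $y,z\in B_1$,
$$V(z)-V(y)\le C(M+|z_*|)-\frac{|z_*|^2-1}{4d}\le CM .$$
Also $|\Delta V|\le CM$ on $B_1$. The interior gradient estimate for Poisson's equation gives $|\nabla V(0)|\le CM$. ∎

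### 5.2 The area law

For a smooth vector field $\psi$ on $\mathbb T$, put
$$\partial_\psi=\sum_i\psi(x_i)\cdot\nabla_{x_i},\qquad\Xi(\psi)=\beta\,\partial_\psi H-\sum_i\operatorname{div}\psi(x_i).$$
Integration by parts gives the Ward identity, a basic tool in the subject (compare [LS, BBNY]):
$$E[\partial_\psi F]=E[\Xi(\psi)F].\tag{12}$$
We use it for smooth $F$ and for $F=\Xi(\psi)$. To justify it, note that $|\psi(x_i)-\psi(x_j)|\le C_\psi|x_i-x_j|$. So for fixed $L$, both $\partial_\psi H$ and $\partial^2_\psi H$ are $O(1+\sum_{i<j}|x_i-x_j|^{2-d})$, and hence square integrable. For the same reason, a cutoff of collisions at distance $\epsilon$ has a $\partial_\psi$-derivative bounded uniformly in $\epsilon$. The cutoff can therefore be removed by dominated convergence.

We now express $\Xi$ through a stress tensor, following the construction of Irving and Kirkwood [IK]. By (9),
$$\partial_\psi H=\sum_i\int\rho(y-x_i)\,\psi(x_i)\cdot\nabla V(y)\,dy+\sum_{i<j}\nabla\kappa(x_i-x_j)\cdot\big(\psi(x_i)-\psi(x_j)\big).$$
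Replacing $\psi(x_i)$ by $\psi(y)$ in the first sum produces
$$\int_{\mathbb T}\psi\cdot\nabla V\,(1-\Delta V)=\int_{\mathbb T}\psi\cdot\nabla V+\int_{\mathbb T}\nabla\psi:\big(\nabla V\otimes\nabla V-\tfrac12|\nabla V|^2I\big).$$
All remaining terms contain a difference $\psi(x)-\psi(y)=\int\nabla\psi\,(x-y)\,d\ell_{x,y}$, where $\ell_{x,y}$ is the uniform probability measure on the segment $[x,y]$. Hence
$$\Xi(\psi)=\beta\int_{\mathbb T}\psi\cdot\nabla V+\beta\int_{\mathbb T}\nabla\psi:dT,\tag{13}$$
where $T$ is the stationary, periodic, matrix-valued random measure
$$\begin{aligned}T={}&\big(\nabla V\otimes\nabla V-\tfrac12|\nabla V|^2I\big)\,dy+\sum_{x\in X}\int\rho(y-x)\,\nabla V(y)\otimes(x-y)\,\ell_{x,y}\,dy\\&+\tfrac12\sum_{x\ne x'\in X}\nabla\kappa(x-x')\otimes(x-x')\,\ell_{x,x'}-\beta^{-1}I\,X .\end{aligned}$$
All segments that contribute have length at most $2$. Lemma 7 and stationarity give $E[|T|(B_1)^2]\le C$.

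For nonzero $k\in(2\pi/L)\mathbb Z^d$, let $\hat X(k)=\int_{\mathbb T}e^{-ik\cdot x}dX$, and define $\hat T(k)$ likewise. Put
$$\mu_k=N^{-2}E|\hat X(k)|^2,\qquad\tau_k=N^{-2}E|\hat T(k)|^2 .$$
The spectral measure of $X$ is $\sum_{k\ne0}\mu_k\delta_k$. Testing $X$ against $\rho(x)e^{ia\cdot x}$, and the entries of $T$ against $\rho$, gives
$$\sup_{a\in\mathbb R^d}\sum_{|k-a|\le1}\mu_k\le C,\qquad\sum_{0<|k|\le1}\tau_k\le C.\tag{14}$$

Apply (12) and (13) with $\psi(x)=ke^{-ik\cdot x}$ and $F=\overline{\hat X(k)}$. Then
$$\partial_\psi F=iN|k|^2,\qquad\Xi(\psi)=i\beta\hat\rho(k)\hat X(k)-i\beta\,k\cdot\hat T(k)k .$$
Cauchy–Schwarz gives
$$\hat\rho(k)\mu_k\le\frac{|k|^2}{\beta N}+|k|^2\sqrt{\tau_k\mu_k}\le\frac{|k|^2}{\beta N}+|k|^4\tau_k+\frac{\mu_k}4 .$$
For $|k|\le1$ it follows that $\mu_k\le4|k|^2/(\beta N)+4|k|^4\tau_k$. Therefore
$$\sum_{0<|k|\le1}\frac{\mu_k}{|k|^{d+1}}\le\frac4{\beta N}\sum_{0<|k|\le1}|k|^{1-d}+4\sum_{0<|k|\le1}|k|^{3-d}\tau_k .$$
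The first sum on the right is a bounded Riemann sum. The second is bounded by (14), **because $d\le3$**. The range $|k|>1$ is also controlled by (14). Thus
$$\sum_{k\ne0}\mu_k|k|^{-d-1}\le C.\tag{15}$$
With (1), this proves the finite-volume bound in Theorem 2(a).

Lemma 7 gives tightness, and uniform integrability of all powers of local counts. So limit states exist and are stationary with intensity one. They almost surely put no point on $\partial(RD)$, so the variance bound passes to the limit. This proves Theorem 2(a).

### 5.3 Incompressible deformations

The next estimate is a form of Mermin's argument [Me]. For the plasma, related arguments appear in [AJ, Le2].

**Lemma 8.** *If $\psi$ is real and $\operatorname{div}\psi=0$, then $E\,\Xi(\psi)^2\le C\int_{\mathbb T}|\nabla\psi|^2$.*

*Proof.* Write $z_{ij}=x_i-x_j$ and $\psi_{ij}=\psi(x_i)-\psi(x_j)$. By (12), $E\,\Xi(\psi)^2=\beta E\,\partial_\psi^2H$. Also
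$$\partial_\psi^2H=\sum_{i<j}\psi_{ij}\cdot\nabla^2g(z_{ij})\psi_{ij}+\partial_{(\psi\cdot\nabla)\psi}H .$$
The last term has mean zero, by (12) with $F=1$. In the first term, translation invariance lets us average over all translates of $\psi$. We then split $g$ as in (9).

Since $\|\psi(\cdot+z)-\psi\|_2\le|z|\|\nabla\psi\|_2$, the contribution of $\kappa$ is at most
$$CN^{-1}\|\nabla\psi\|_2^2\;E\sum_{i<j}|z_{ij}|^{2-d}1_{\{|z_{ij}|\le2\}}\le C\|\nabla\psi\|_2^2,$$
by Lemma 7.

For the smooth part, write $\psi=\sum_qc_qe^{iq\cdot x}$, so that $\|\nabla\psi\|_2^2=N\sum_q|q|^2|c_q|^2$. We have
$$\nabla^2(g*\rho_2)(z)=-\frac1N\sum_k\Pi(k)e^{ik\cdot z},\qquad\Pi(k)=\hat\rho(k)^2\frac{k\otimes k}{|k|^2},\quad\Pi(0)=0 .$$
Put $\Pi_q(k)=\frac12\Pi(k+q)+\frac12\Pi(k-q)-\Pi(k)$. The contribution of $g*\rho_2$ is
$$E\sum_{i,j}\sum_q(1-\cos q\cdot z_{ij})\,\bar c_q\cdot\nabla^2(g*\rho_2)(z_{ij})c_q=N\sum_q\bar c_q\cdot\Big(\Pi(q)+\sum_{k\ne0}\mu_k\Pi_q(k)\Big)c_q .$$
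Since $q\cdot c_q=0$, we have $\Pi(q)c_q=0$. It remains to show that $\sum_{k\ne0}\mu_k|\Pi_q(k)|\le C|q|^2$.

For $|q|\ge1$ this follows from (14) and the rapid decay of $\hat\rho$. For $|q|\le1$ it follows from (15) and the bound
$$|\Pi_q(k)|\le C|q|^2|k|^{-d-1}.$$
This bound holds for $|k|\le2|q|$ because $\Pi$ is bounded. It holds for $|k|>2|q|$ by Taylor's formula, since $|\nabla^2\Pi(k)|\le C|k|^{-d-1}$. ∎

### 5.4 Proof of Theorem 2(b) and (c)

Let $P$ be a limit state; $E$ now refers to $P$. For a real, smooth, compactly supported vector field $\psi$, put $I(\psi)=\limsup_L\|\Xi(\psi)\|_{L^2(P_L)}$. This is finite by (13) and Lemma 7.

We claim that for real $\varphi\in C_c^\infty$ and bounded $\mathcal T$-measurable $A$,
$$\big|E[A\,X(\psi\cdot\nabla\varphi)]\big|\le I(\psi)\,\|A\,X^\circ(\varphi)\|_2.\tag{16}$$
First let $A$ and $A'$ be bounded smooth functions of finitely many statistics $X(f_j)$, with $f_j\in C_c^\infty(\mathbb R^d\setminus\operatorname{supp}\psi)$. For large $L$ we have $\partial_\psi A=\partial_\psi A'=0$. Apply (12) to $F=A(X(\varphi)-A')$, use Cauchy–Schwarz, and pass to the limit. This gives
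$$\big|E[A\,X(\psi\cdot\nabla\varphi)]\big|\le I(\psi)\,\|A(X(\varphi)-A')\|_2 .$$
By density, this extends to all bounded $A$ and square-integrable $A'$ that depend only on the configuration outside $\operatorname{supp}\psi$. Taking $A'=E[X(\varphi)\mid\mathcal T]$ proves (16).

*Nondegeneracy.* Let $\mathcal I$ be the invariant σ-field. The ergodic theorem, applied to local functions, shows that $\mathcal I\subset\mathcal T$ modulo null sets. We have $E[X(B_R)\mid\mathcal I]=\lambda|B_R|$ for a random intensity $\lambda$. Since $|B_R|^2\operatorname{Var}\lambda\le CR^{d-1}$, it follows that $\lambda=1$.

Fix $\varphi\ne0$. In (16), take $\psi=\nabla\varphi$, and let $A$ be the indicator of the event $\{E[X^\circ(\varphi)^2\mid\mathcal I]=0\}$. The right side vanishes, and the left side is $EA\cdot\int|\nabla\varphi|^2$. Hence
$$E[X^\circ(\varphi)^2\mid\mathcal I]>0\quad\text{almost surely}.\tag{17}$$

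*Centring for $d=2$.* Fix a vector $e$, and a linear function $l$ with $\nabla^\perp l=e$. Let $\zeta$ be smooth, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. For large $r$ put
$$\psi_r=\nabla^\perp\big[l(x)\,\zeta(\log|x|/\log r)\big].$$
This field is divergence free, equals $e$ on $B_{\sqrt r}$, and vanishes outside $B_r$. In between, $|\nabla\psi_r|\le C/(|x|\log r)$. By Lemma 8, $I(\psi_r)^2\le C/\log r\to0$.

So (16) gives $E[X(\partial_e\varphi)\mid\mathcal T]=0$ for all $e$ and $\varphi$. Every test function with integral zero is a sum of such derivatives. Thus $E[X(\varphi)\mid\mathcal T]=\lambda'\int\varphi$ for some random variable $\lambda'$, and this extends to all $\varphi\in L^1$. As before, the area law forces $\lambda'=1$. Therefore
$$E[X(\varphi)\mid\mathcal T]=\int\varphi.\tag{18}$$

*Ergodic components.* Let $P_\omega=P(\cdot\mid\mathcal I)(\omega)$. Since $\int\operatorname{Var}_{P_\omega}X(B_R)\,dP\le CR^{d-1}$, Fatou's lemma shows that the right side of (3), for the ball, is finite under almost every $P_\omega$. So almost every $P_\omega$ satisfies (4), and Theorem 1 applies to it.

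It remains to transfer (17) and (18) to $P_\omega$. For $G\in L^1(P)$ and $r\in\mathbb N$, let $G_r=E[G\mid\mathcal F_{B_r^c}]$. Since $\mathcal I\subset\mathcal F_{B_r^c}$ modulo null sets, $E[(G-G_r)1_O\mid\mathcal I]=0$ for every event $O$ in a countable algebra generating $\mathcal F_{B_r^c}$. So $G_r$ is also a version of the conditional expectation under almost every $P_\omega$. By backward martingale convergence, $\limsup_rG_r$ is a version of $E[G\mid\mathcal T]$ both under $P$ and under almost every $P_\omega$.

Apply this to $G=X(\varphi)$, for a countable $L^1$-dense family of test functions $\varphi$. By (17), $X$ is not $\mathcal T$-measurable under $P_\omega$, so $\sigma_D>0$. This proves (b). For $d=2$, (18) holds under $P_\omega$, which proves (c). ∎

## 6. Sharpness of Theorem 1

**Proposition 9.** *(a) Let $b(R)\ge1$ tend to infinity. There is a factor $X$ of a marked Poisson process with $\operatorname{Var}X(B_R)=O(b(R)R^{d-1})$ whose standardized ball integrals have a non-Gaussian subsequential limit.*

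*(b) There is a centred factor of a marked Poisson process, with variance $O(R^{d-1})$ on both balls and cubes, such that $R^{-(d-1)/2}X([0,R]^d)$ has a non-Gaussian subsequential limit.*

*Proof.* Let $\Psi\ne0$ be a real Schwartz function on $\mathbb R$ with $\hat\Psi$ supported in $\{1\le|\xi|\le2\}$. Let
$$Y(x)=\sum_y\prod_{j=1}^d\Psi'(x_j-y_j),$$
where $y$ runs over a unit-rate Poisson process. Let $Y_n$ be independent copies of $Y$, and identify fields with the measures that have them as densities. A nondegenerate linear statistic of $Y$ has positive fourth cumulant, so it is not Gaussian.

(a) Put $X(x)=\sum_nn!\,R_n^{-(d+1)/2}Y_n(x/R_n)$. We have $\operatorname{Var}Y(B_t)\le C\min(t^{2d},t^{d-1})$. So the $n$th term contributes at most $Cu_n(R)$ to $R^{1-d}\operatorname{Var}X(B_R)$, where
$$u_n(R)=(n!)^2\min\big(1,(R/R_n)^{d+1}\big).$$
Starting from $R_0=1$, choose $R_n$ so large that $u_n(R)\le2^{-n}b(R)$ for all $R\ge1$, and $u_n(R_{n-1})\le2^{-n}$. The series then converges in $L^2$, and the variance bound holds. At $R=R_n$ the other terms contribute $o((n!)^2)$. So the standardized integral converges to the standardization of $Y(B_1)$.

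(b) Write $x=(x_1,x')$, let $R_n=n!$, and put $X(x)=\sum_nR_n^{-(d-1)/2}Y_n(x_1,x'/R_n)$. Its spectral measure is finite and supported in $\{|\xi_1|\ge1\}$, so (4) holds.

We have $\|\Psi(\cdot+t)-\Psi\|_2^2\le C\min(1,t^2)$. So the $n$th term contributes at most $C\min(R/R_n,R_n/R)^{d-1}$ to $R^{1-d}\operatorname{Var}X([0,R]^d)$. The sum over $n$ is bounded, and at $R=R_n$ the other terms are negligible. The normalized $n$th term has the law of $Y([0,R_n]\times[0,1]^{d-1})$. This converges to the difference of two independent copies of a nondegenerate Poisson integral, which has positive fourth cumulant. ∎
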